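\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Pos}{\mathcal P}
\newcommand{\Id}{\mathcal J}
\newcommand{\Ord}{\mathcal O}
\newcommand{\Ent}{\mathcal S}
\newcommand{\Y}{\mathbb Y}
\newcommand{\Nz}{\mathbb N_0}
\newcommand{\Nb}{\overline{\mathbb N}}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ee}{\mathrm e}

\title[Martin boundaries of posets and Young graphs]
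{Attractive Paintboxes and the Martin Boundaries of Finite Posets and Multidimensional Young Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Zhang proved that the Martin boundary of the graph of rooted trees is minimal and consists of recursive paintboxes. We extend this classification from trees to all finite posets. Every boundary point is again minimal, and the boundary points correspond bijectively to attractive paintboxes, which are growth rules given by a log-supermodular function and a family of dust rates. The same argument proves Vershik's conjecture that the extremal central measures of a distributive lattice form a closed set. We then find the boundary explicitly for Young diagrams of arbitrary dimension \(d\): an extremal central measure is determined by its frequencies, and all monotone frequencies occur. For \(d=2\) this is Thoma's theorem. In particular, there is a unique Plancherel measure in every dimension, and it has a limit shape.
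\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The boundary problem}
Let \(\Pos\) be the graded graph of isomorphism classes of finite posets, in which an edge adds one maximal element. For \(s,t\in\Pos\), let \(K_s(t)\) be the probability that the first \(|s|\) elements of a uniform linear extension of \(t\) form a copy of \(s\). The Martin boundary of \(\Pos\) consists of the pointwise limits of \((K_s(t))_s\) as \(|t|\to\infty\). Each limit defines a central measure, that is, a random infinite path \((X_n)\) whose past is uniform given its present vertex. A boundary point is minimal if this measure is extremal. One asks which limits occur and which of them are minimal.

Removing the root of a tree leaves a forest, and the forests span a copy of the Hoffman graph inside \(\Pos\). Zhang \cite[Theorem~A]{Zha26} proved that its boundary is minimal and is parametrized by recursive paintboxes. His proof rests on the hook formula and on the independence of the branches at the root. Neither is available for a general poset.

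Central measures on \(\Pos\) are the unlabelled version of the order-invariant measures on causal sets of Brightwell and Luczak \cite{BL11,BL12}. They showed that an extremal order-invariant measure combines a measure on a fixed poset with exchangeable antichains. These antichains are the dust in Definition~\ref{def:paintbox} below. They left open the classification of the measures on a fixed poset.

For a fixed poset \(P\), the relevant graph is the distributive lattice \(\Id(P)\) of finite ideals. Vershik conjectured that its extremal central measures always form a closed set \cite[Section~6]{Ver13}. The main example is the \(d\)-dimensional Young graph \(\Y_d=\Id(\Nz^d)\). The boundary of \(\Y_2\) is the Thoma simplex \cite{Tho64,VK81}. For \(d\ge3\), Vershik asked whether an extremal measure is determined by its frequencies, and in particular how many analogues of the Plancherel measure there are \cite[Problem~1]{Ver21}. He traces the case \(d=3\) to his work with Kerov in the 1980s \cite{Ver13}. The results known to us concern frequencies carried by lines \cite{Ver21,Ver22}.

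\subsection{Main results}
We write \(D(v)=\{w:w<v\}\). An element \(v\) is \emph{addable} to an ideal \(J\) if \(v\notin J\) and \(D(v)\subseteq J\). We then write \(J+v=J\cup\{v\}\).

\begin{definition}[Attractive paintbox]\label{def:paintbox}
Let \(Q\) be a countable poset, possibly finite or empty, in which every \(D(v)\) is finite. Let \(\varphi:\Id(Q)\to(0,\infty)\) satisfy \(\varphi(\varnothing)=1\), and let \(\delta:\Id(Q)\to[0,1]\). Put \(q(J,v)=\varphi(J+v)/\varphi(J)\). The triple \((Q,\varphi,\delta)\) is an \emph{attractive paintbox} if, for all \(J,J'\in\Id(Q)\),
\begin{gather}
\sum_{v\text{ addable to }J}q(J,v)+\sum_{D\in\Id(J)}\delta(D)=1,\label{eq:total}\\
\varphi(J\cup J')\,\varphi(J\cap J')\ge\varphi(J)\,\varphi(J').\label{eq:super}
\end{gather}
\end{definition}

To sample from a paintbox, start with \(J=\varnothing\). At each step, add \(v\) to \(J\) with probability \(q(J,v)\), or create a new \emph{dust} element with strict down-set \(D\subseteq J\) with probability \(\delta(D)\). Dust elements stay maximal and are not put into \(J\). The sample \(X_n\) consists of the elements produced in the first \(n\) steps. Condition \eqref{eq:super} says that \(q(J,v)\) is nondecreasing in \(J\).

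Call a nonempty class \(\mathcal H\subseteq\Pos\) \emph{hereditary} if it is closed under taking ideals and each member is a proper ideal of another member.

\medskip
\noindent\textbf{Theorem A (Boundary classification).}
Sampling is a bijection from the isomorphism classes of attractive paintboxes onto the Martin boundary of \(\Pos\), and every boundary point is minimal. For a hereditary class \(\mathcal H\), the full and minimal boundaries both consist of the paintboxes whose samples lie in \(\mathcal H\).

Moreover, let \(\mathcal A\) be a set of posets of size \(n\ge1\), and put \(K_{\mathcal A}=\sum_{s\in\mathcal A}K_s\). The samples of any boundary point \(\xi\) satisfy
\begin{equation}\label{eq:conc}
\Prob\{|K_{\mathcal A}(X_M)-K_{\mathcal A}(\xi)|>\eps\}
\le2\exp\bigl(-2\eps^2(M-n)/n^2\bigr),\qquad M>n.
\end{equation}

\medskip
When \(\mathcal H\) is the class of forests, the attractive paintboxes are exactly the recursive paintboxes, and we recover Zhang's theorem (Example~\ref{ex:trees}). The estimate \eqref{eq:conc} gives a uniform rate for the convergence of nested samples proved in \cite{Zha26}. The next result settles Vershik's conjecture.

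\medskip
\noindent\textbf{Corollary B (Distributive lattices).}
Let \(P\) be an infinite poset with finite principal ideals and finitely many ideals of each size. Every point of the Martin boundary of \(\Id(P)\) is minimal, so the central measures form a Bauer simplex. A normalized nonnegative harmonic function on \(\Id(P)\) is extremal if and only if it satisfies \eqref{eq:super}.

\medskip
For \(P=\Nz^d\) we can list all the solutions. Let \(\Nb=\Nz\cup\{\infty\}\) be the one-point compactification. A \emph{diagram} is a finite ideal \(I\subset\Nz^d\), and \(\pi_I\) denotes the uniform probability measure on \(I\), viewed on \(\Nb^d\). Let \(\Theta_d\) be the set of probability measures \(\alpha\) on \(\Nb^d\) such that
\[
\alpha(\Nz^d)=0,\qquad \alpha(z+e_i)\le\alpha(z)\quad\text{whenever }z_i<\infty.
\]
We give \(\Theta_d\) the weak topology. The set \(\Theta_2\) is the Thoma simplex: the masses at \((j,\infty)\) and \((\infty,j)\) are the row and column frequencies, and the remaining mass sits at \((\infty,\infty)\).

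\medskip
\noindent\textbf{Theorem C (Thoma's theorem in every dimension).}
Diagrams \(I_j\) with \(|I_j|\to\infty\) converge in the Martin compactification of \(\Y_d\) if and only if the measures \(\pi_{I_j}\) converge weakly. This induces a homeomorphism \(\alpha\mapsto\mu^\alpha\) from \(\Theta_d\) onto the Martin boundary, which is the set of extremal central measures. The measure \(\mu^\alpha\) is the only central measure under which \(\pi_{X_n}\to\alpha\) almost surely.

\medskip
\noindent\textbf{Theorem D (Plancherel measure and limit shape).}
For every \(d\ge2\), exactly one central measure on \(\Y_d\) satisfies \(|X_n\cap W|/n\to0\) almost surely for every proper ideal \(W\) of \(\Nz^d\). Under this measure, the union of the unit cubes of \(X_n\), scaled by \(n^{-1/d}\), almost surely converges in measure to the bounded set \(\{r_d\le1\}\) defined in \eqref{eq:wulff}.

\medskip
The set \(\{r_d\le1\}\) is a Wulff shape, and its complement in the orthant is convex. Theorem~\ref{thm:shape} gives limit shapes for all the measures \(\mu^\alpha\). For \(d\ge3\) we do not obtain closed formulas for the shape or for the transition probabilities.

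\subsection{Proof strategy}
Fishburn's correlation inequality takes the place of the hook formula. It shows that deleting a maximal element from a poset of size \(N\) changes the law of the first \(n\) elements by at most \(n/N\). This gives minimality at once. It also shows that two ideals which differ in a small proportion of their elements have nearly the same Martin kernel. To prove Theorem C, it therefore suffices to show that the frequencies determine \(X_n\) up to \(o(n)\) boxes.

We do this in three steps. First, a sorting argument shows that cutting a thin slab off a diagram has a small entropy cost. Hence frequencies are conserved, and the mass \(\alpha(z)\) lives on the length scale \(n^{1/m}\), where \(m\) is the number of infinite coordinates of \(z\). Second, every scaling limit of the growth on that scale maximizes an entropy functional at all times. Third, a monotonicity formula shows that the only such limit is the growing Wulff shape.

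The second step follows the usual scheme for variational principles of random surfaces \cite{CKP01,She05}; see \cite{Sun18} for two-dimensional tableaux. The third step is related to Kerov's description of the planar limit shape as an attractor \cite{Ker93}.

\subsection{Organization}
Sections~\ref{sec:kernels} and~\ref{sec:paintboxes} prove Theorem A and Corollary B. Sections~\ref{sec:cut}, \ref{sec:entropy} and~\ref{sec:shape} carry out the three steps above and prove Theorems C and D.

\subsection*{Conventions}
Ideals are down-sets. A function of several variables is monotone if it is nondecreasing in each variable. We use \(|\cdot|\) for cardinality and for Lebesgue measure, and \((N)_n=N(N-1)\cdots(N-n+1)\). The constant \(C\) may change from line to line.

\section{Finite posets, paths, and sampling kernels}\label{sec:kernels}

\subsection{Paths and central measures}
For a finite poset \(I\), let \(e(I)\) be its number of linear extensions. Let \(\Ord(I)\subseteq[0,1]^I\) be the polytope of order-preserving maps. Its volume is \(V(I)=e(I)/|I|!\). A uniform point of \(\Ord(I)\) consists of \(|I|\) independent uniform variables, arranged according to an independent uniform linear extension. For an ideal \(J\) of \(I\), the probability that this extension begins with a prescribed linear extension of \(J\) is
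\[
\varphi_I(J)=e(I\setminus J)/e(I).
\]
We set \(\varphi_I(J)=0\) if \(J\not\subseteq I\). The Martin kernel of \(\Id(P)\), normalized as a probability, is \(K_J(I)=e(J)\varphi_I(J)\).

In \(\Pos\), the edges leaving \(s\) are indexed by the ideals of \(s\), each ideal being the strict down-set of the new element. Paths from the empty poset to \(t\) correspond to partial orders on \(\{1,\dots,|t|\}\) that are isomorphic to \(t\) and are extended by the usual order. Each such order arises from \(|\operatorname{Aut}(t)|\) linear extensions of \(t\). Hence the normalized Martin kernel of \(\Pos\) is the function \(K_s(t)=\sum_{J\cong s}e(J)\varphi_t(J)\) of the introduction.

We identify a boundary point with its central measure. We use the following standard facts about graded graphs with finite levels; see \cite[Chapter~7]{BO17} or \cite[Section~2]{Zha26}. Under a central measure \(\mu\), each sequence \(K_s(X_N)\) is a reverse martingale with mean \(\mu(X_{|s|}=s)\). The measure is extremal if and only if all the limits are almost surely constant, and in that case it is a boundary point. Every central measure is a unique mixture of extremal ones.

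\subsection{Stability of the kernels}
We need Chan and Pak's extension \cite[Theorem~3.4]{CP23} of Fishburn's inequality \cite{Fis84}. It states that, for ideals \(J\subseteq I\) and \(J'\subseteq I'\) of a finite poset,
\begin{equation}\label{eq:fishburn}
V(I\setminus J)\,V(I'\setminus J')\le
V\bigl((I\cup I')\setminus(J\cup J')\bigr)\,V\bigl((I\cap I')\setminus(J\cap J')\bigr).
\end{equation}

\begin{lemma}[Stability]\label{lem:stable}
Let \(I\) be an ideal of a finite poset \(I'\), and let \(J\) be an ideal of \(I\) of size \(n\). Then
\begin{equation}\label{eq:stable}
\varphi_{I'}(J)\ge\Bigl(1-\frac{n\,|I'\setminus I|}{|I'|}\Bigr)\varphi_I(J).
\end{equation}
Hence the laws of the first \(n\) elements of uniform linear extensions of \(I\) and \(I'\) are within \(n|I'\setminus I|/|I'|\) in total variation.
\end{lemma}
\begin{proof}
With \(J'=\varnothing\), inequality \eqref{eq:fishburn} reads \((|I|)_n\,\varphi_I(J)\le(|I'|)_n\,\varphi_{I'}(J)\). The ratio \((|I|)_n/(|I'|)_n\) is the probability that a uniform \(n\)-subset of \(I'\) avoids \(I'\setminus I\). A union bound gives \eqref{eq:stable}.
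\end{proof}

\subsection{Concentration and minimality}

\begin{proposition}[Minimality]\label{prop:minimal}
Every Martin boundary point of \(\Pos\), or of a lattice \(\Id(P)\) as in Corollary~B, satisfies \eqref{eq:conc} for every set \(\mathcal A\) of vertices of level \(n\), and is minimal.
\end{proposition}
\begin{proof}
Let \(X_k\) be the set of the first \(k\) elements of a uniform linear extension of a finite poset \(I\) with \(|I|\ge M\). As \(k\) decreases from \(|I|\) to \(M\), the variables \(Y_k=K_{\mathcal A}(X_k)\) form a martingale. Summing \eqref{eq:stable} over \(\mathcal A\) and over its complement gives
\[
Y_k\ge(1-n/k)Y_{k-1},\qquad 1-Y_k\ge(1-n/k)(1-Y_{k-1}).
\]
Given \(X_k\), the variable \(Y_{k-1}\) therefore lies in an interval of length \(n/(k-n)\). Since \(\sum_{k>M}n^2/(k-n)^2\le n^2/(M-n)\), the Azuma--Hoeffding inequality gives \eqref{eq:conc} with \(I\) in place of \(\xi\).

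Level \(M\) is finite and the event in \eqref{eq:conc} is defined by a strict inequality, so the bound passes to the limit \(I\to\xi\). By Borel--Cantelli, \(K_s(X_M)\to K_s(\xi)\) almost surely under \(\xi\). Thus \(\xi\) is extremal.
\end{proof}

The constant in the exponent of \eqref{eq:conc} cannot be improved for general lattices, as one sees by taking \(n=1\) and a fair coin on the Pascal graph.

\section{Attractive paintboxes and the Martin boundary}\label{sec:paintboxes}

\subsection{Nested samples}
Fix a paintbox \(\omega=(Q,\varphi,\delta)\). The state of its sampling chain is a pair \((J,(n_D)_D)\), where \(n_D\) counts the dust elements with strict down-set \(D\). Every sequence of moves that leads to this state has probability \(\varphi(J)\prod_D\delta(D)^{n_D}\).

Consider a path in \(\Pos\), viewed as a labelled poset \(s\). A sequence of moves that produces it is specified by an ideal \(J\) of \(s\) containing all nonmaximal elements, together with an isomorphism \(\iota\) of \(J\) onto an ideal of \(Q\). The probability of the path is
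\[
\sum_{(J,\iota)}\varphi(\iota J)\prod_{v\in s\setminus J}\delta(\iota D(v)).
\]
This does not depend on the labelling, so sampling defines a central measure \(\mu^\omega\) on \(\Pos\).

\begin{proposition}[Extremality and recovery]\label{prop:nested}
The measure \(\mu^\omega\) is extremal, and almost surely \(\varphi_{X_N}(J)\to\varphi(J)\) for all \(J\in\Id(Q)\). The measure \(\mu^\omega\) determines \(\omega\) up to isomorphism.
\end{proposition}
\begin{proof}
Given the states from time \(N\) on, all sequences of moves leading to the state at time \(N\) are equally likely. Each corresponds to \(\prod_Dn_D!\) linear extensions of \(X_N\). Hence, for \(N\ge|J|\), the variable \(\varphi_{X_N}(J)\) is the conditional probability that the first \(|J|\) moves add the elements of \(J\) in a prescribed admissible order. It is thus a reverse martingale with mean \(\varphi(J)\). Let \(Z\) be the family of the almost sure limits of all \(\varphi_{X_N}(J)\) and all \(K_s(X_N)\). We show that \(Z\) is constant.

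Run two copies of the chain in continuous time, each with total rate one. The lower copy starts from the empty state and the upper copy from any reachable state. We use the basic coupling of attractive particle systems. If the lower copy adds an element of \(Q\) that the upper copy already has, it moves alone. Any other move of the lower copy is available to the upper copy at a rate at least as large, by \eqref{eq:super}, and they make it together. The upper copy makes its remaining moves alone.

The lower sample is then always an ideal of the upper sample, and both have size \((1+o(1))t\) at time \(t\). By Lemma~\ref{lem:stable}, the two copies have the same limit \(Z\). So the law of \(Z\) does not depend on the initial state. By the Markov property, \(Z\) is independent of every initial segment of the chain, and is therefore constant. This proves the first two assertions.

Once \(v\in Q\) is addable, it is added with probability at least \(q(D(v),v)>0\) at each step. By induction, the infinite sample almost surely contains \(Q\). Also \(n_D/N\to\delta(D)\) for every \(D\), by the law of large numbers. If \(v\) is a dust element with strict down-set \(D\), symmetry gives \(\varphi_{X_N}(D+v)\le1/n_D\to0\). Consequently, on almost every path, \(Q\) is the set of elements \(v\) with \(\lim_N\varphi_{X_N}(D(v)+v)>0\), and \(\varphi\) and \(\delta\) are given by the limits above. Two paintboxes with the same central measure share such a path, and so are isomorphic.
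\end{proof}

\subsection{Limits of finite posets}

\begin{proposition}[Paintbox representation]\label{prop:limit}
Every Martin boundary point of \(\Pos\) equals \(\mu^\omega\) for some attractive paintbox \(\omega\).
\end{proposition}
\begin{proof}
Let \(P_k\) be finite posets of sizes \(N_k\to\infty\) whose kernels converge. For an ideal \(J\) of \(P_k\) and an addable element \(v\), put
\[
\psi_k(J)=\frac{V(P_k\setminus J)}{N_k^{|J|}V(P_k)},\qquad
q_k(J,v)=\frac{\psi_k(J+v)}{\psi_k(J)}.
\]
Then \(q_k(J,v)\) is \(1-|J|/N_k\) times the probability that a uniform linear extension continues with \(v\) after \(J\). In particular, \(\sum_vq_k(J,v)=1-|J|/N_k\). By \eqref{eq:fishburn} with \(I=I'=P_k\), the function \(\psi_k\) satisfies \eqref{eq:super}, so \(q_k(J,v)\) is nondecreasing in \(J\).

Let \(a\ne v\) be addable to \(J\). When \(v\) is added, no other rate decreases and the total rate does not increase. Thus \(q_k(J+v,a)\le q_k(J,a)+q_k(J,v)\); this observation also appears in \cite[Section~3]{Vir26}. Since \(q_k(J,a)q_k(J+a,v)=q_k(J,v)q_k(J+v,a)\), we obtain
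\begin{equation}\label{eq:small}
q_k(J,v)\le q_k(J+a,v)\le q_k(J,v)\Bigl(1+\frac{q_k(J,v)}{q_k(J,a)}\Bigr).
\end{equation}

Take all limits in \(k\) along a fixed nonprincipal ultrafilter, and let \(P^*\) be the ultraproduct of the \(P_k\). A finite ideal \(J\) of \(P^*\) is represented, for almost all \(k\), by an isomorphic ideal \(J_k\) of \(P_k\). Put \(\varphi(J)=\lim_k\psi_k(J_k)\). This function is nonincreasing and satisfies \eqref{eq:super}. Hence the finite ideals with \(\varphi(J)>0\) are exactly the finite ideals of their union \(Q\). Since \(\sum_{|J|=n}\varphi(J)\le1\), the poset \(Q\) is countable. For \(D\subseteq J\) in \(\Id(Q)\), set
\[
\delta_J(D)=\lim_{\eps\downarrow0}\lim_k
\sum\bigl\{q_k(J_k,v):v\notin J_k,\ D(v)=D_k,\ q_k(J_k,v)\le\eps\bigr\}.
\]
At most \(1/\eps\) elements have \(q_k(J_k,v)>\eps\). If \(\eps\) is not one of the values \(q(J,v)\), then for almost all \(k\) these elements represent exactly the \(v\in Q\) with \(q(J,v)>\eps\). Therefore \(\sum_vq(J,v)+\sum_D\delta_J(D)=1\). If \(a\in Q\) is addable to \(J\), then \(q(J,a)>0\), and \eqref{eq:small} gives \(\delta_{J+a}(D)=\delta_J(D)\). So \(\delta_J(D)=\delta_D(D)=:\delta(D)\), and \(\omega=(Q,\varphi,\delta)\) is an attractive paintbox.

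It remains to compare the sampling laws. Fix finitely many sequences of \(n\) moves of \(\omega\). Choose \(\eps>0\) smaller than \(q(D(v),v)\) for every \(v\in Q\) that they use. Call \(v\in P_k\) \emph{small} if \(q_k(D(v),v)\le\eps\). A linear extension of \(P_k\) \emph{follows} a sequence of moves if it uses \(v_k\) for each move \(v\in Q\), and a small element with strict down-set \(D_k\) for each dust move \(D\). For almost all \(k\), these events are disjoint for distinct sequences, and each produces the same labelled poset as its sequence.

By the monotonicity of \(q_k\), the conditional probability of following the next move is at least \(q_k(J_k,v_k)\) for a move \(v\) made from \(J\). For a dust move \(D\), it is at least
\[
\sum\{q_k(D_k,v):v\text{ small},\ D(v)=D_k\}-n\eps,
\]
whose limit is at least \(\delta(D)-n\eps\). Let \(\eps\downarrow0\) and then exhaust all sequences. This gives \(\lim_kK_s(P_k)\ge\mu^\omega(X_n=s)\) whenever \(|s|=n\). Both sides sum to one over \(s\), so they are equal.
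\end{proof}

\subsection{Boundary classification}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:nested}, sampling is injective on isomorphism classes and produces extremal measures, which are boundary points. It is surjective by Proposition~\ref{prop:limit}. Proposition~\ref{prop:minimal} gives minimality and \eqref{eq:conc}.

A hereditary class \(\mathcal H\) contains every path to each of its members, so its kernels are those of \(\Pos\). A limit of members of \(\mathcal H\) has its samples in \(\mathcal H\). Conversely, a paintbox whose samples lie in \(\mathcal H\) is the almost sure limit of these samples, and its measure remains extremal on \(\mathcal H\).
\end{proof}

\begin{proof}[Proof of Corollary B]
By Proposition~\ref{prop:minimal}, the extremal measures form the Martin boundary, which is compact. A boundary function is a limit of functions \(\psi_k\) as in the proof of Proposition~\ref{prop:limit}, extended by zero to ideals not contained in \(P_k\). It therefore satisfies \eqref{eq:super}.

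Conversely, suppose that \(\varphi\ge0\) satisfies \(\varphi(\varnothing)=1\), \(\varphi(J)=\sum_v\varphi(J+v)\) and \eqref{eq:super}. Its support is \(\Id(Q)\) for an ideal \(Q\) of \(P\), and \((Q,\varphi,0)\) is an attractive paintbox. By Proposition~\ref{prop:nested}, all the limits of \(\varphi_{X_N}(J)\) are constant. Hence \(\varphi\) is extremal.
\end{proof}

\begin{example}[Rooted trees]\label{ex:trees}
Suppose that the samples are forests, meaning that every \(D(v)\) is a chain. Then \(Q\) is a forest, and \(\delta\) is supported on the empty and principal ideals. With \(h_v=|\{w\in X_N:w\ge v\}|\), the hook formula gives \(\varphi_{X_N}(J)=\prod_{v\in J}h_v/(N)_{|J|}\). By Proposition~\ref{prop:nested}, \(\varphi(J)=\prod_{v\in J}p_v\), where \(p_v=\lim h_v/N\). Now \eqref{eq:super} is an equality, and \eqref{eq:total} is equivalent to
\[
1=\delta(\varnothing)+\sum_{v\text{ minimal}}p_v,\qquad
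p_v=\delta(D(v)+v)+\sum_{w\text{ child of }v}p_w.
\]
After adjoining a root of mass one, these are the recursive paintboxes of \cite{Zha26}, with relative branch masses \(p_w/p_v\), and the sampling rules agree.
\end{example}

\section{Cutting diagrams and conservation of frequencies}\label{sec:cut}

\subsection{The cost of a cut}

\begin{lemma}[Cutting off a slab]\label{lem:cut}
Let \(I\subset\Nz^d\) be a diagram of size \(N\ge1\), let \(k\ge1\) and \(1\le i\le d\), and put \(I'=\{v\in I:v_i<k\}\) and \(I''=I\setminus I'\). With \(C\) depending only on \(d\),
\[
V(I')V(I'')\le V(I)\exp\bigl(Ck^{1/5}N^{1-1/(5d)}\bigr).
\]
\end{lemma}
\begin{proof}
Put \(\theta=kN^{-1/d}\), so that the exponent is \(CN\theta^{1/5}\). If \(d=1\), the ratio \(V(I')V(I'')/V(I)\) is \(1\) for \(k\ge N\), and is \(\binom Nk\le(\ee/\theta)^{\theta N}\) otherwise. This suffices. Now let \(d\ge2\) and \(i=d\), and let \(h(b)\) be the height of the column of \(I\) over \(b\in\Nz^{d-1}\).

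\emph{Sorting.} Fix \(0\le s\le\eta\le1\). Given \(x'\in\Ord(I')\) and \(x''\in\Ord(I'')\), arrange the numbers \(x'_v+s\) and \(x''_v\) in increasing order within each column. If \(b\le\tilde b\), then for every \(t\) column \(b\) has at least as many entries \(\le t\) as column \(\tilde b\). Hence the sorted array lies in \((1+\eta)\Ord(I)\). Ties occur on a null set and are ignored.

The \emph{pattern} of \((x',x'')\) records which sorted positions came from \(x'\). For a fixed pattern, sorting is a translation followed by a permutation of coordinates. So the pairs with a given pattern have volume at most \((1+\eta)^NV(I)\). There are at most \(2^N\) patterns, which proves the lemma when \(\theta\) is bounded below. We may thus assume that \(\theta\) is small, and we take \(\eta=\theta^{1/4}\) and \(L=\lceil\theta^{-1/4}\rceil\).

\emph{Short and tall columns.} A column with \(h\le k\) has only one pattern. A column with \(h>Lk\) has \(\binom hk\le\exp(h\log(\ee L)/L)\) patterns. Together these columns have at most \(\exp(N\log(\ee L)/L)\) patterns.

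\emph{The remaining columns.} Their bases lie in the ideal \(B=\{b:h(b)>k\}\), which has at most \(n=N/k\) points. Put \(l=n^{1/(d-1)}\). At most \((d-1)n/l\) axis-parallel lines contain \(l\) or more points of \(B\). A point of \(B\) on none of these lines has \(b_j+1<l\) for all \(j\), and such points are covered by at most \(l^{d-2}=n/l\) lines. Hence the bases with \(k<h\le Lk\) can be partitioned into \(M\le dn/l\) chains, and
\[
Mk^2\le dN\theta^{d/(d-1)}\le dN\theta.
\]

For such a base \(b\), set \(x''_{b,j'}=3\) when \(h(b)\le j'<Lk\). The pattern in column \(b\) is determined by the numbers
\[
a_j(b)=\#\{j':k\le j'<Lk,\ x''_{b,j'}-x'_{b,j}<s\},\qquad 0\le j<k.
\]
Encode these numbers by their values at the first base of each chain and their increments along the chain. This gives an integer vector of fixed length at most \(N\).

For fixed \(j,j'\), the condition in braces changes between consecutive bases only if \(s\) lies between the two values of \(x''_{b,j'}-x'_{b,j}\). Along a chain, \(x'_{b,j}\) and \(x''_{b,j'}\) are nondecreasing, so their difference has total variation at most \(4\). The initial values contribute at most \(Lk^2\) per chain. For \(s\) uniform on \([0,\eta]\), the mean \(\ell^1\)-norm of the code is therefore at most \(5MLk^2/\eta\le\beta N/2\), where \(\beta=20d\theta^{1/2}\le1/2\).

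By Markov's inequality and Fubini's theorem, there is an \(s\) for which the norm is at most \(\beta N\) on at least half of \(\Ord(I')\times\Ord(I'')\). The number of codes with such a norm is at most
\[
\beta^{-\beta N}\Bigl(\sum_{a\in\mathbb Z}\beta^{|a|}\Bigr)^N\le\exp\bigl(N\beta\log(1/\beta)+3N\beta\bigr).
\]
We conclude that
\[
\tfrac12V(I')V(I'')\le V(I)\exp\Bigl(N\Bigl[\eta+\frac{\log(\ee L)}L+\beta\log\frac1\beta+3\beta\Bigr]\Bigr).
\]
The bracket is \(O(\theta^{1/5})\). The factor \(\frac12\) is absorbed because \(N\theta^{1/5}\ge1\).
\end{proof}

Let \(z\in\Nb^d\) have \(m\ge1\) infinite coordinates. For \(k\ge1\), put
\[
B_{z,k}=\{v\in\Nb^d:\ v_i=z_i\text{ if }z_i<\infty,\ \ v_i\ge k\text{ if }z_i=\infty\}.
\]
These clopen sets decrease to \(\{z\}\) as \(k\to\infty\).

\begin{corollary}[Decoupling]\label{cor:density}
Let \(I\) be a diagram with \(|I|\le N\), and let \(x\) be uniform in \(\Ord(I)\). The restriction of \(x\) to \(I\cap B_{z,k}\) has density at most \(\exp(N\gamma(N,k))\) with respect to the uniform law on \(\Ord(I\cap B_{z,k})\). Here
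\[
\gamma(N,k)=C_z\bigl(N^{-1/(5d)}+(kN^{-1/m})^{1/5}\bigr),
\]
and \(C_z\ge1\) depends only on \(z\).
\end{corollary}
\begin{proof}
In Lemma~\ref{lem:cut} we have \(\Ord(I)\subseteq\Ord(I')\times\Ord(I'')\). So the restriction to either piece has density at most \(V(I')V(I'')/V(I)\). Each piece is a translate of a diagram, so we may cut it again, and the density bounds multiply. For each finite coordinate \(z_i\), at most two cuts isolate \(\{v_i=z_i\}\). What remains is an \(m\)-dimensional diagram. Apply the lemma in dimension \(m\) to cut it at \(k\) in each direction.
\end{proof}

\subsection{Frequencies}
We use continuous time in two settings. For a central measure on \(\Y_d\), add the boxes at the jumps of an independent Poisson process of rate one, and let \(x_v\in(0,\infty]\) be the arrival time of \(v\). For a diagram \(I\) of size \(N\), take \(x\) uniform in \(N\Ord(I)\) and restrict time to \([0,N]\). In both settings put \(I_t=\{v:x_v\le t\}\). Given \(I_T\), the array \((x_v/T)_{v\in I_T}\) is uniform in \(\Ord(I_T)\). Also \(\Prob\{|I_T|>2T\}\le\ee^{-T/3}\).

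\begin{lemma}[Conservation of frequencies]\label{lem:conserve}
Fix \(z\). With probability tending to one as \(T_0\to\infty\), uniformly over both settings,
\[
\Bigl|\frac{|I_t\cap B_{z,k}|}t-\frac{|I_T\cap B_{z,k}|}T\Bigr|\le C\sqrt{\gamma(t,k)}
\qquad\text{for all }k\ge1\text{ and }T_0\le t\le T.
\]
\end{lemma}
\begin{proof}
Write \(B=B_{z,k}\), fix \(T\ge1\), and condition on \(I_T\) with \(|I_T|\le2T\). The multiset of coordinates of a uniform point of \(\Ord(I_T\cap B)\) is that of \(n\le2T\) independent uniform variables. By the Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas90}, the probability that their count in some interval \([0,s]\) differs from \(sn\) by more than \(\lambda\) is at most \(2\exp(-2\lambda^2/n)\). Take \(\lambda=2T\sqrt{\gamma(2T,k)}\). Corollary~\ref{cor:density} gives
\[
\Prob\Bigl\{\sup_{0\le s\le1}\bigl||I_{sT}\cap B|-s|I_T\cap B|\bigr|>\lambda\Bigm|I_T\Bigr\}
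\le2\ee^{-2T\gamma(2T,k)}\le2\ee^{-\sqrt T}.
\]
For \(k>2T\) the intersection is empty. Take a union bound over \(k\le2T\) and over the scales \(T\ge T_0\) of the form \(2^j\), or \(N2^{-j}\) in the finite setting. Outside an event of vanishing probability, the ratio \(|I_t\cap B|/t\) stays within \(4\sqrt{\gamma(2T,k)}\) of its value at \(T\) for \(t\in[T/2,T]\), at every such scale. These errors decrease geometrically with the scale, and summing them proves the lemma.
\end{proof}

\begin{proposition}[Existence and continuity of frequencies]\label{prop:freq}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item The weak limits of \(\pi_I\) as \(|I|\to\infty\) are exactly the points of \(\Theta_d\).
\item Under any central measure, \(\pi_{X_n}\) converges almost surely to a random \(\alpha\in\Theta_d\). Almost surely, for each \(z\), all large \(t\) and all \(k\),
\begin{equation}\label{eq:freq}
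\bigl||I_t\cap B_{z,k}|/t-\alpha(B_{z,k})\bigr|\le C\sqrt{\gamma(t,k)}.
\end{equation}
\item If diagrams \(I^{j}\) converge to a boundary point \(\mu\) and \(\pi_{I^{j}}\to\alpha\), then \(\pi_{X_n}\to\alpha\) almost surely under \(\mu\).
\end{enumerate}
\end{proposition}
\begin{proof}
If \(z_i<\infty\), then \(\pi_I(B_{z+e_i,k})\le\pi_I(B_{z,k})\). Passing to the limit and letting \(k\to\infty\) shows that limits lie in \(\Theta_d\). Conversely, fix \(\alpha\in\Theta_d\) and \(T>0\). For each \(z\), take the lattice points that agree with \(z\) in its finite coordinates and satisfy \(v_i+1\le(\alpha(z)T)^{1/m}\) in its \(m\) infinite coordinates. The union of these sets is a diagram of size at most \(T\). It has at least \((\alpha(z)-o(1))T\) points in any neighbourhood of any \(z\). Its empirical measure therefore tends to \(\alpha\), which proves (i).

For fixed \(k\), the points of \(\{0,\dots,k-1\}^d\) and the sets \(B_{z,k}\) for the other \(z\in\{0,\dots,k-1,\infty\}^d\) partition \(\Nb^d\). Their diameters tend to zero as \(k\to\infty\). So weak convergence can be tested on these clopen sets, and (ii) follows from Lemma~\ref{lem:conserve} and \(|I_t|/t\to1\).

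For (iii), apply Lemma~\ref{lem:conserve} to \(I^j\) with \(T=|I^j|\) and \(T_0=t\). For fixed \(t\), the law of \(I_t\) converges to its law under \(\mu\), since its binomial size converges to a Poisson variable. Letting \(t\to\infty\) shows that \(|I_t\cap B_{z,k}|/t\to\alpha(B_{z,k})\) in \(\mu\)-probability. Now use (ii).
\end{proof}

\section{The entropy of monotone profiles}\label{sec:entropy}

Fix \(m\ge2\). We use three classical facts about monotone functions on boxes in \(\R^m\). A finite monotone function is differentiable almost everywhere \cite{CC87}. Its distributional partial derivatives are measures that dominate its pointwise partial derivatives. Finally, by Helly's theorem, every sequence of monotone functions with values in \([0,\infty]\) has a subsequence converging to a monotone function at all continuity points of the limit, hence almost everywhere.

\subsection{The local entropy}
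For \(p\in[0,\infty)^m\), let \(Z_n(p,\eta)\) be the volume of the convex set of monotone arrays \(Y\) on \(\{0,\dots,n-1\}^m\) with \(|Y_v-p\cdot v|\le\eta n\) for all \(v\). Define
\[
\sigma(p)=\lim_{\eta\downarrow0}\limsup_{n\to\infty}n^{-m}\log Z_n(p,\eta),\qquad H(p)=\ee^{\sigma(p)}.
\]
Scaling gives \(H(\lambda p)=\lambda H(p)\) for \(\lambda>0\). Moreover,
\begin{equation}\label{eq:Hbounds}
\min_ip_i\le H(p)\le\ee\min_ip_i.
\end{equation}
For the lower bound, take \(Y_v=p\cdot v+\zeta_v\) with arbitrary \(\zeta_v\in[0,\min_ip_i]\). For the upper bound, keep only the order constraints in direction \(i\). Each line then contributes at most \(((p_i+2\eta)n)^n/n!\).

Fix \(R>0\). For diagrams \(I_\ell\subset[0,R\ell-1]^m\), given along a sequence \(\ell\to\infty\), and a down-set \(A\subseteq(0,R)^m\), write \(I_\ell/\ell\to A\) if \(\ell^{-1}(I_\ell+[0,1)^m)\) converges to \(A\) in measure. Since these are down-sets, \(I_\ell\) then eventually contains all lattice points of \(\ell\Gamma\), for each closed cube \(\Gamma\) in the interior of \(A\). The boundary of \(A\) has measure zero.

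\begin{lemma}[Gluing]\label{lem:glue}
Suppose that \(I_\ell/\ell\to A\). Let \(f\in C^1([0,R]^m)\) have all partial derivatives at least \(c>0\), and let \(\tau>0\). Then
\[
\liminf_{\ell\to\infty}\ell^{-m}\log\vol\bigl\{Y\text{ monotone on }I_\ell:|Y_v-\ell f(v/\ell)|\le\tau\ell\text{ for all }v\bigr\}
\ge\int_A\sigma(\nabla f).
\]
\end{lemma}
\begin{proof}
Put \(F(v)=\ell f(v/\ell)\) and fix a small \(\eta>0\). Choose finitely many disjoint closed cubes in the interior of \(A\) that cover all but \(\eta\) of its measure, and on each of which \(\nabla f\) varies by at most \(\eta\) in \(\ell^1\)-norm. For each cube, choose a value \(p\) of \(\nabla f\) on it such that \(\sigma(p)\ge\sigma(\nabla f)-\eta\) throughout the cube. Then choose \(n\ge1/\eta\) with \(n^{-m}\log Z_n(p,\eta)\ge\sigma(p)-\eta\).

Fill the cube, dilated by \(\ell\), with a grid of lattice blocks of side \(n\) separated by gaps of width \(\lceil4\eta n/c\rceil\). Let \(G\) be the union of all the blocks. For large \(\ell\), we have \(G\subseteq I_\ell\) and \(|I_\ell\setminus G|\le C\eta\ell^m\), with \(C\) independent of \(\eta\).

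On a block with least point \(o\), choose \((Y_{o+v}-F(o))_v\) freely in the set defining \(Z_n(p,\eta)\). Then \(|Y-F|\le2\eta n\) on the block. Between comparable points in different blocks of one cube, \(F\) increases by at least \(4\eta n\). Between comparable points of different cubes, it increases by an amount of order \(\ell\). So \(Y\) is monotone on \(G\) for large \(\ell\). Let \(\kappa\) be the largest of the numbers \(2\eta n\), and extend \(Y\) to \(I_\ell\) by
\[
Y_v=\max\bigl(\{F(v)-\kappa\}\cup\{Y_w:w\in G,\ w\le v\}\bigr).
\]
This extension is monotone and within \(\kappa\) of \(F\).

Finally, put \(a=\tau/(2mR)\). Add \(a|v|_1\) to every \(Y_v\), and add an arbitrary \(\zeta_v\in[0,a]\) when \(v\notin G\). The resulting array is monotone, and is within \(\tau\ell\) of \(F\) for large \(\ell\). By Fubini's theorem, these arrays fill a volume \(a^{|I_\ell\setminus G|}\prod_{\text{blocks}}Z_n(p,\eta)\). The function \(\sigma(\nabla f)\) is bounded by \eqref{eq:Hbounds}, so the logarithm of this volume is at least \(\ell^m(\int_A\sigma(\nabla f)-C\eta)\). Let \(\eta\downarrow0\).
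\end{proof}

\begin{corollary}[Concavity]\label{cor:concave}
The function \(H\) is continuous and monotone on \([0,\infty)^m\), and \(H(p+p')\ge H(p)+H(p')\).
\end{corollary}
\begin{proof}
Let \(p,p'\) have positive coordinates. Lemma~\ref{lem:glue}, applied to a linear function on the unit cube, gives \(\liminf_nZ_n(p,\eta)^{1/n^m}\ge H(p)\) for every \(\eta>0\). The Brunn--Minkowski inequality gives
\[
Z_n(p+p',2\eta)^{1/n^m}\ge Z_n(p,\eta)^{1/n^m}+Z_n(p',\eta)^{1/n^m}.
\]
Thus \(H\) is superadditive on the open orthant, and hence concave and continuous there. By \eqref{eq:Hbounds} it is continuous at the boundary. Superadditivity extends by continuity, and it implies monotonicity because \(H\ge0\).
\end{proof}

\subsection{The variational principle}
A \emph{profile} is a monotone function \(w:(0,R)^m\to[0,1]\cup\{2\}\). Its domain is \(A(w)=\{w\le1\}\). We identify profiles that agree almost everywhere and use the \(L^1\) metric, which is separable. The entropy and the deficiency of a profile are
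\[
\Ent(w)=\int_{A(w)}\sigma(\nabla w),\qquad
\Def(w)=\sup\{\Ent(w'):A(w')=A(w)\}-\Ent(w).
\]
The supremum is finite: it is bounded above because \(\sigma(\nabla w')\le\ee\,\partial_1w'\), and bounded below by taking \(w'\) linear on the domain. The value \(\Ent(w)=-\infty\) is allowed. For a diagram \(I\subset[0,R\ell-1]^m\) and \(x\in\Ord(I)\), let \(w_{x,\ell}(y)\) equal \(x_{\lfloor\ell y\rfloor}\) if \(\lfloor\ell y\rfloor\in I\), and \(2\) otherwise.

\begin{proposition}[Variational principle]\label{prop:variational}
If \(\Def(w)>c\), then \(w\) has an open neighbourhood \(U\) such that, for all large \(\ell\) and all diagrams \(I\subset[0,R\ell-1]^m\), a uniform \(x\in\Ord(I)\) satisfies
\[
\Prob\{w_{x,\ell}\in U\}\le\exp(-c\ell^m).
\]
\end{proposition}
\begin{proof}
Otherwise the bound fails along a sequence \(\ell\to\infty\), with diagrams \(I_\ell\) and balls \(U_\ell\) shrinking to \(w\). Then \(I_\ell/\ell\to A=A(w)\). To reach a contradiction, it suffices to prove that
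\begin{align}
\liminf\ell^{-m}\log\vol(\ell\,\Ord(I_\ell))&\ge\Ent(w')\quad\text{whenever }A(w')=A,\label{eq:lower}\\
\limsup\ell^{-m}\log\vol\{\ell x:x\in\Ord(I_\ell),\ w_{x,\ell}\in U_\ell\}&\le\Ent(w).\label{eq:upper}
\end{align}

For \eqref{eq:lower}, extend \(w'|_A\) by \(1\) on the rest of \((0,\infty)^m\) and by \(0\) elsewhere. This is a monotone function on \(\R^m\). Let \(w'_h\) be its mollification at scale \(h\). The gradient of \(w'_h\) dominates the mollification of \(\nabla w'\), which converges almost everywhere to \(\nabla w'\). For \(0<\tau<1/3\), put
\[
f_h(y)=\tau+(1-3\tau)w'_h(y)+\tau|y|_1/(mR).
\]
This function takes values in \([\tau,1-\tau]\) on \([0,R]^m\). By Lemma~\ref{lem:glue}, the left side of \eqref{eq:lower} is at least \(\int_A\sigma(\nabla f_h)\). These integrands are bounded below uniformly in \(h\). Fatou's lemma and Corollary~\ref{cor:concave} give the lower bound \(\Ent(w')+|A|\log(1-3\tau)\). Let \(\tau\downarrow0\).

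For \eqref{eq:upper}, fix \(0<\eps<1\) and \(M>0\), and put \(\sigma_M=\max(\sigma,-M)\). Almost every \(y\in A\) is an interior point, a point of differentiability of \(w\), and a Lebesgue point of \(\sigma_M(\nabla w)\). For such a point, put \(p=\nabla w(y)\) and choose \(\eta>0\) with
\[
\limsup_nn^{-m}\log Z_n(p,\eta)<\sigma_M(p)+\eps.
\]
Every sufficiently small closed cube \(\Gamma\) centred at \(y\), of side \(s\), has two properties. The doubled cube lies in \(A\), and on it \(w\) is within \(\eta s/4\) of its tangent plane at \(y\). The average of \(\sigma_M(\nabla w)\) over \(\Gamma\) is at least \(\sigma_M(p)-\eps\). By Vitali's covering theorem, finitely many disjoint cubes of this kind cover all but \(\eps\) of the measure of \(A\).

The value of a monotone function at a point lies between its averages over small cubes just below and just above that point. Hence, for large \(\ell\), every profile in \(U_\ell\) is within \(\eta s/2\) of the tangent plane on \(\Gamma\). On a lattice block of side \(n=\lfloor s\ell\rfloor\) in \(\ell\Gamma\), the array \(\ell x\) therefore lies in a fixed set of volume \(Z_n(p,\eta)\).

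For large \(\ell\), at most \(2\eps\ell^m\) points of \(I_\ell\) lie outside these blocks. They lie on at most \((R\ell)^{m-1}\) lines in the first direction. A line with \(j\) of these points contributes a volume of at most \(\ell^j/j!\le\eps^{-j}\ee^{\eps\ell}\). So the left side of \eqref{eq:upper} is at most
\[
\int_A\sigma_M(\nabla w)+\eps\bigl(M+2R^m+2\log(1/\eps)+R^{m-1}\bigr).
\]
Let \(\eps\downarrow0\) and then \(M\to\infty\).
\end{proof}

\section{Limit shapes and the boundary of the Young graphs}\label{sec:shape}

\subsection{The Wulff shape}
For \(m\ge2\) and \(y\in(0,\infty)^m\), define
\begin{equation}\label{eq:wulff}
g(y)=\min\{p\cdot y:H(p)\ge1\},\qquad r(y)=r_m(y)=|\{g\le1\}|\;g(y)^m.
\end{equation}
We also set \(r_1(y)=y\). The function \(g\) is concave, monotone and homogeneous of degree one. By \eqref{eq:Hbounds}, \(|y|_1/\ee\le g(y)\le|y|_1\). The normalization gives \(|\{r\le t\}|=t\).

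Any minimizer in \eqref{eq:wulff} is a supergradient of \(g\). So at almost every \(y\), the unique minimizer is \(\nabla g(y)\), and \(H(\nabla g(y))=1\). At such points,
\begin{equation}\label{eq:dual}
y\cdot p\ge g(y)H(p)\quad(p\ge0),\qquad H(\nabla r)=mr/g.
\end{equation}
If \(H(p)>0\), equality in the first relation forces \(p=H(p)\nabla g(y)\).

We use polar coordinates \(y=r^{1/m}\theta\), where \(r(\theta)=1\). Lebesgue measure becomes \(dr\,\nu(d\theta)\) for a probability measure \(\nu\), and \(\partial_r=(mr)^{-1}y\cdot\nabla\). For a monotone function \(u\), \eqref{eq:dual} gives
\begin{equation}\label{eq:radial}
H(\nabla u)\le H(\nabla r)\,\partial_ru\quad\text{almost everywhere}.
\end{equation}

\subsection{A monotonicity formula}
For a monotone \(u:(0,\infty)^m\to[0,\infty]\), let \(u^{t,\eps}(y)\) equal \(u(y+(\eps,\dots,\eps))/t\) where this is at most \(1\), and \(2\) elsewhere. A point \(y\) of \(\{u\le t\}\) satisfies \(\prod_iy_i\le|\{u\le t\}|\). So if this volume is finite, then \(\{u\le t\}\cap(\eps,\infty)^m\) is bounded, and \(u^{t,\eps}\) is a profile for large \(R\).

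\begin{proposition}[Rigidity]\label{prop:rigid}
Let \(u:(0,\infty)^m\to[0,\infty]\) be monotone and let \(a>0\). Suppose that
\begin{enumerate}[label=(\roman*)]
\item for all \(t,\eps>0\), we have \(|\{u\le t\}|=at\) and
\[
|\{u\le t\}\setminus(\eps,\infty)^m|\le Ct(\eps t^{-1/m})^{1/10};
\]
\item for arbitrarily large \(t\), \(\Def(u^{t,\eps})\to0\) as \(\eps\downarrow0\) along the rationals.
\end{enumerate}
Then \(u=r/a\).
\end{proposition}
\begin{proof}
Replacing \(u\) by \(au\), we may assume that \(a=1\). By (i), \(u>0\), and \(\{u\le t\}\) contains a cube \((0,ct^{1/m})^m\), where \(c>0\) depends only on \(C\). Thus \(u\) is locally bounded. By (ii), \(H(\nabla u)>0\) almost everywhere. By \eqref{eq:radial}, \(\partial_ru>0\) almost everywhere, and we can write
\[
\frac{H(\nabla r)}{H(\nabla u)}=\frac1{\partial_ru}+\Delta,\qquad\Delta\ge0.
\]

\emph{First variation.} Let \(\psi(t,r)\) be smooth, with \(\psi_t\) bounded and \(\psi_r\ge0\), and suppose that it vanishes for \(t\) outside a compact subset of \((0,\infty)\). Choose \(t_*\) as in (ii) beyond this subset. For small \(\lambda>0\), the map \(t\mapsto t+\lambda\psi(t,r)\) is an increasing bijection of \([0,t_*]\). Hence \(w=u+\lambda\psi(u,r)\) is monotone, and \(w^{t_*,\eps}\) has the same domain as \(u^{t_*,\eps}\). By Corollary~\ref{cor:concave},
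\[
H(\nabla w)\ge(1+\lambda\psi_t)H(\nabla u)+\lambda\psi_rH(\nabla r).
\]
It follows that
\[
\int_{\{u\le t_*\}\cap(\eps,\infty)^m}
\log\Bigl(1+\lambda\psi_t+\lambda\psi_r\Bigl(\frac1{\partial_ru}+\Delta\Bigr)\Bigr)dy\le\Def(u^{t_*,\eps}).
\]
The integrand is at least \(-2\lambda\sup|\psi_t|\). Let \(\eps\downarrow0\), divide by \(\lambda\), and let \(\lambda\downarrow0\). Two applications of Fatou's lemma give
\begin{equation}\label{eq:variation}
\int\Bigl[\psi_t(u,r)+\psi_r(u,r)\Bigl(\frac1{\partial_ru}+\Delta\Bigr)\Bigr]dy\le0.
\end{equation}

\emph{A convex quantity.} Let \(\rho(t,\theta)\) be the length of \(\{r:u(r^{1/m}\theta)\le t\}\). Then \(\int\rho(t,\theta)\,d\nu=t\). On almost every ray, \(u\) has a positive derivative almost everywhere, so it pulls null sets back to null sets. Thus \(\rho(\cdot,\theta)\) is locally absolutely continuous, with \(\rho(u,\theta)=r\) and \(\dot\rho(u,\theta)=1/\partial_ru\) for almost every \(r\). In the variables \((t,\theta)\), with \(t=u\), Lebesgue measure is \(\dot\rho\,dt\,d\nu\). Put
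\[
G(t,r)=\sqrt{t^2+r^2},\qquad E(t)=\int G(t,\rho(t,\theta))\,d\nu.
\]
The function \(E\) is nondecreasing and \(2\)-Lipschitz, and \(E(0+)=0\). By Jensen's inequality,
\begin{equation}\label{eq:jensen}
E(t)\ge\sqrt2\,t,\quad\text{with equality only if }\rho(t,\cdot)=t\text{ almost everywhere}.
\end{equation}

Take \(\psi=b(t)G_r(t,r)\) in \eqref{eq:variation}, where \(b\ge0\) is smooth with compact support in \((0,\infty)\). We obtain
\[
\iint\bigl[b'G_r\dot\rho+bG_{tr}\dot\rho+bG_{rr}\dot\rho^2\bigr]dt\,d\nu+\int b(u)G_{rr}\Delta\,dy\le0.
\]
Add to this the identity
\[
0=\iint\frac d{dt}\bigl[b\,G_t(t,\rho)\bigr]dt\,d\nu=\iint\bigl[b'G_t+bG_{tt}+bG_{tr}\dot\rho\bigr]dt\,d\nu.
\]
The terms containing \(b'\) sum to \(-\int b''E\,dt\). We also have \(G_{tt}+2G_{tr}\dot\rho+G_{rr}\dot\rho^2=(t\dot\rho-\rho)^2/G^3\) and \(G_{rr}=t^2/G^3\). Discard the nonnegative contribution of \(\{\dot\rho=0\}\) to the quadratic term and return to the variable \(y\). The result is
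\begin{equation}\label{eq:monotone}
\int b''E\,dt\ge\int b(u)\,\mathcal D\,dy,\qquad
\mathcal D=\frac1{G(u,r)^3}\Bigl[\frac{(u-r\partial_ru)^2}{\partial_ru}+u^2\Delta\Bigr]\ge0.
\end{equation}
So \(E\) is convex, and \(E(t)/t\) is nondecreasing. Since \(0\le E'\le2\), letting \(b\uparrow1\) gives \(\int\mathcal D\,dy\le2\).

\emph{The limit at infinity.} The functions \(u_s(y)=u(s^{1/m}y)/s\) satisfy (i) with the same constant. The quantity in \eqref{eq:monotone} for \(u_s\) is \(\mathcal D_s(y)=s\mathcal D(s^{1/m}y)\). Since \(\mathcal D\) is integrable, \(\mathcal D_s\to0\) in \(L^1\) on compact subsets of \((0,\infty)^m\) as \(s\to\infty\). Choose a sequence \(s\to\infty\) along which \(\mathcal D_s\to0\) and \(u_s\to\bar u\) almost everywhere. By (i), the functions \(u_s\) are locally uniformly bounded, and the sets \(\{u_s\le t\}\) are tight. Hence \(|\{\bar u\le t\}|=t\) for all \(t\), and \(0<\bar u<\infty\).

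At almost every point, \(\mathcal D_s\to0\) implies
\[
\partial_ru_s\to\bar u/r,\qquad H(\nabla u_s)\to H(\nabla r)\,\bar u/r.
\]
The vectors \(\nabla u_s\) are nonnegative and \(y\cdot\nabla u_s\to m\bar u\), so they are bounded. Every limit point \(p\) satisfies \(y\cdot p=m\bar u=gH(p)\). The equality case of \eqref{eq:dual} now gives \(\nabla u_s\to(\bar u/r)\nabla r\) almost everywhere. By Fatou's lemma, \(\partial_i\bar u\ge(\bar u/r)\partial_ir\) in the sense of distributions. Since \(r\) is positive and locally Lipschitz, \(\bar u/r\) has nonnegative distributional derivatives. It therefore has a monotone version \(f\).

For \(\lambda>1\), the inequality \(f(\lambda y)\ge f(y)\) gives \(\{rf\le\lambda^mt\}\subseteq\lambda\{rf\le t\}\). These two sets have the same volume for every \(t\), so \(f(\lambda y)=f(y)\) almost everywhere. For almost all \(y,y'\) and large \(j\), we get \(f(y)=f(2^jy)\ge f(y')\). Thus \(f\) is constant, and the volume normalization gives \(\bar u=r\).

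By Scheff\'e's lemma, \(|\{u_s\le1\}\mathbin\triangle\{r\le1\}|\to0\). Equivalently, \(\int|\rho(s,\theta)/s-1|\,d\nu\to0\), so \(E(s)/s\to\sqrt2\) along our sequence. Since \(E(t)/t\) is nondecreasing, equality holds in \eqref{eq:jensen} for every \(t\). Hence \(u=r\) almost everywhere, and everywhere by monotonicity.
\end{proof}

\subsection{Limit shapes}
If \(z\) has \(m\) infinite coordinates and \(v\in\Nz^m\), let \((z;v)\in\Nz^d\) be the point obtained by replacing these coordinates with \(v\). Along a path, let \(N_v\in\{1,2,\dots,\infty\}\) be the step at which the box \(v\) is added.

\begin{theorem}[The frequencies determine the shape]\label{thm:shape}
Consider any central measure on \(\Y_d\), and let \(\alpha=\lim_n\pi_{X_n}\). Almost surely, for every \(z\) with \(\alpha(z)>0\),
\begin{equation}\label{eq:shape}
T^{-1}N_{(z;\lfloor T^{1/m}y\rfloor)}\longrightarrow r_m(y)/\alpha(z)\qquad(T\to\infty),
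\end{equation}
locally uniformly in \(y\in(0,\infty)^m\), where \(m\) is the number of infinite coordinates of \(z\).
\end{theorem}
\begin{proof}
Fix \(z\). If \(m=1\), then \(\alpha(B_{z,k})=\alpha(z)\). So \(X_n\) meets the corresponding line in an initial segment of length \((\alpha(z)+o(1))n\), which gives \eqref{eq:shape}.

Let \(m\ge2\). By the law of large numbers for the Poisson process, we may replace \(N_v\) by the arrival time \(x_v\). Put \(\ell=T^{1/m}\) and \(u_T(y)=x_{(z;\lfloor\ell y\rfloor)}/T\), and first let \(T\) run through the powers of two. We claim that almost surely, on \(\{\alpha(z)>0\}\), every subsequential limit \(u\) of \(u_T\) satisfies the hypotheses of Proposition~\ref{prop:rigid} with \(a=\alpha(z)\).

Given \(t,\eps>0\), put \(k=\lceil\eps\ell\rceil\). Then
\[
|\{u_T\le t\}\cap[k/\ell,\infty)^m|=|I_{tT}\cap B_{z,k}|/T.
\]
For large \(T\) we have \(|I_{tT}|\le2tT\), and then the set on the left lies in \([0,R]^m\) with \(R=2t\eps^{1-m}\). If \(|\{u=t\}|=0\), we can therefore pass to the limit in \eqref{eq:freq} and obtain
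\[
\bigl||\{u\le t\}\cap(\eps,\infty)^m|-\alpha(z)t\bigr|\le Ct(\eps t^{-1/m})^{1/10}.
\]
This excludes only countably many \(t\), and right-continuity extends the bound to all \(t\). Letting \(\eps\downarrow0\) gives \(|\{u\le t\}|=\alpha(z)t\), and hypothesis (i) follows. In particular, \(|\{u=t\}|=0\) for every finite \(t\).

Next fix an integer \(t\ge1\) and a rational \(\eps>0\). On \(\{|I_{tT}|\le2tT\}\), the set \(I_{tT}\cap B_{z,k}\) is a translate of a diagram in \([0,R\ell-1]^m\). Let \(w_T\) be the profile of the array \(x/(tT)\) on this diagram. By Corollary~\ref{cor:density}, the conditional law of the array given \(I_{tT}\) has density at most \(\exp(c\ell^m/2)\) for large \(T\). Here \(c=C_{z,t}\,\eps^{1/5}\), with a deterministic constant \(C_{z,t}\).

By separability, countably many of the neighbourhoods \(U\) from Proposition~\ref{prop:variational} cover \(\{\Def>c\}\). For each of them and all large \(T\),
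\[
\Prob\{|I_{tT}|\le2tT,\ w_T\in U\}\le\ee^{-cT/2}.
\]
By Borel--Cantelli, almost surely every limit point of \((w_T)\) has deficiency at most \(c\). If \(u_T\to u\) along a subsequence, then \(w_T\to u^{t,\eps}\) along the same subsequence. Thus \(\Def(u^{t,\eps})\le C_{z,t}\,\eps^{1/5}\), simultaneously for the countably many pairs \((t,\eps)\). This is hypothesis (ii), and the claim is proved.

Helly's theorem and Proposition~\ref{prop:rigid} give \(u_{2^j}\to r/\alpha(z)\). The convergence is locally uniform, since the functions are monotone and the limit is continuous. Finally, \(u_{s2^j}(y)=u_{2^j}(s^{1/m}y)/s\) for \(1\le s\le2\), so the convergence holds along all real \(T\).
\end{proof}

\subsection{Boundary classification}

\begin{proof}[Proof of Theorem C]
Call a path \emph{regular} if its kernels converge, \(\pi_{X_n}\) converges to some \(\alpha\in\Theta_d\), and \eqref{eq:shape} holds. Under every central measure, almost every path is regular.

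Let \((X_n)\) and \((X'_n)\) be regular paths with the same \(\alpha\), and fix \(\eps>0\). The measure \(\alpha\) is purely atomic. Choose a finite set \(F\) of atoms with \(\alpha(F)>1-\eps\). For each \(z\in F\), choose a finite union \(\Gamma_z\) of closed cubes in \(\{y\in(0,\infty)^m:r_m(y)<\alpha(z)\}\) with \(|\Gamma_z|>(1-\eps)\alpha(z)\). By \eqref{eq:shape}, for large \(n\) both \(X_n\) and \(X'_n\) contain all boxes \((z;v)\) with \(z\in F\) and \(v\in n^{1/m}\Gamma_z\). These sets of boxes eventually lie in disjoint neighbourhoods of the points \(z\). Hence \(\liminf|X_n\cap X'_n|/n\ge(1-\eps)^2\), and so \(|X_n\mathbin\triangle X'_n|=o(n)\).

Apply Lemma~\ref{lem:stable} to \(X_n\cap X'_n\) inside each of the two diagrams. It shows that the two paths have the same limiting kernels. The marginals of a central measure are the expectations of its limiting kernels. Therefore there is at most one central measure under which \(\pi_{X_n}\to\alpha\) almost surely.

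By Proposition~\ref{prop:freq}(i), for each \(\alpha\in\Theta_d\) there are diagrams \(I_j\) with \(|I_j|\to\infty\) and \(\pi_{I_j}\to\alpha\). By part (iii), every subsequential Martin limit of any such sequence has frequency \(\alpha\) almost surely. So the measure \(\mu^\alpha\) exists, and \(\pi_{I_j}\to\alpha\) implies \(I_j\to\mu^\alpha\).

The measures \(\mu^\alpha\) are distinct. By compactness, Martin convergence of \(I_j\) therefore implies weak convergence of \(\pi_{I_j}\), and every boundary point is some \(\mu^\alpha\). If \(\alpha_j\to\alpha\), choose large diagrams \(I_j\) such that \(\pi_{I_j}\) is within \(1/j\) of \(\alpha_j\) and \(I_j\) is within \(1/j\) of \(\mu^{\alpha_j}\). Then \(I_j\to\mu^\alpha\), so \(\mu^{\alpha_j}\to\mu^\alpha\). The space \(\Theta_d\) is compact by Proposition~\ref{prop:freq}(i), so this continuous bijection is a homeomorphism. All boundary points are minimal by Corollary B.
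\end{proof}

\begin{proof}[Proof of Theorem D]
Each slab \(\{v_i<k\}\) is a proper ideal, and each proper ideal lies in a finite union of slabs. So all proper ideals have frequency zero exactly when \(\alpha\) is the point mass at \((\infty,\dots,\infty)\). Existence and uniqueness follow from Theorem C.

By Theorem~\ref{thm:shape}, the rescaled diagram almost surely contains each compact subset of \(\{r_d<1\}\) for all large \(n\). The rescaled diagram and the set \(\{r_d\le1\}\) both have volume one, so the measure of their symmetric difference tends to zero.
\end{proof}

\end{document}
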